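\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\MS}{\operatorname{MS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Polarizations and analytic hypoellipticity]{Polarizations, Treves Curves, Complex Planck Constants and analytic hypoellipticity of Sums of Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X_1,\dots,X_p$ be real vector fields with analytic coefficients on an open set $\Omega\subset\R^n$. We assume that they span the tangent space together with their iterated brackets. Except in Theorem 4.1, they are also linearly independent at each point. Our subject is the operator
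\begin{equation}
L=\sum_{j=1}^pX_j^2 .
\end{equation}
It is $C^\infty$ hypoelliptic [Ho]. It is called analytic hypoelliptic in $\Omega$ if, on every open subset of $\Omega$, $u$ is analytic whenever $Lu$ is.

We write $X_j(x,\xi)$ for the symbol of $-iX_j$. The characteristic set
\[
\Sigma=\{(x,\xi):\ \xi\ne0,\ X_1(x,\xi)=\dots=X_p(x,\xi)=0\}
\]
is a manifold of codimension $p$. It is symplectic exactly off the analytic set
\begin{equation}
\Sigma'=\{\rho\in\Sigma:\ \det\big(\{X_j,X_k\}(\rho)\big)=0\}.
\end{equation}
The matrix in (1.2) will be called the Levi form.

Baouendi and Goulaouic [BG] found the first sum of squares with smooth, non-analytic solutions. Treves [Tr1] and Tartakoff [T] proved analytic hypoellipticity when $\Sigma'$ is empty; see also [M2], [Sj2]. In [Tr1] Treves conjectured that it fails whenever $\Sigma$ contains a curve that is symplectically orthogonal to $T\Sigma$. Such curves lie in $\Sigma'$, and are now called Treves curves. He later proposed a necessary and sufficient condition in terms of a stratification of $\Sigma$ [Tr2]. The sufficiency was disproved by Albano, Bove and Mughetti [ABM], who list the necessity as an open problem.

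The closest earlier result on necessity is due to M\'etivier [M1]. He treated the case in which the symplectic form is degenerate and of constant rank on $\Sigma$, so that $\Sigma'=\Sigma$. When the rank varies, the results known to us concern special classes of operators. For pairs of vector fields in $\R^3$ they are due to Helffer [H], Pham The Lai and Robert [LR], Hanges and Himonas [HH], and Christ [C1], [C2]. Chanillo [Ch] obtained classes in higher dimensions from Kirillov theory, and further ones appear in [CHL] and [HRW]. These proofs rest on a spectral problem attached to the operator.

The main result of this paper, Theorem 3.6, is a converse to the theorem of Treves and Tartakoff up to codimension two:

\begin{quote}
\emph{If $L$ is analytic hypoelliptic, then $\Sigma'$ has codimension at least two in $\Sigma$.}
\end{quote}

\noindent Thus the conjecture of [Tr1] holds whenever the Treves curves fill a hypersurface of $\Sigma$. No symmetry is assumed. The dimension, the number of fields, the step, the size of the kernel of the Levi form and the order of vanishing of its determinant are all arbitrary. The number two cannot be increased.

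The theorem has three consequences, proved in Section 4. First, it determines all sums of squares that are analytic hypoelliptic on some open set, provided the generic rank $p$ of the fields is not divisible by four, or $n\le p+2$. For instance, if $4\nmid p$ and $n\ge p+2$, there are none. Second, for independent, bracket generating holomorphic vector fields, $\sum Z_j\bar Z_j$ is analytic hypoelliptic exactly when it is elliptic or the $Z_j$ span a holomorphic contact structure. Third, under condition $Y(q)$, the Kohn Laplacian is not analytic hypoelliptic if the Levi determinant vanishes on a hypersurface, in particular if the signature of the Levi form changes.

Our starting point is the method of [Ch]. There one induces a representation from a polarizing subalgebra, obtains a Schr\"odinger operator, and, as in [H], gives complex values to the parameter that defines the non-symplectic stratum. We have no group, but we show that a polarization still exists at suitable points of any hypersurface in $\Sigma'$. It turns $L$ into a perturbation of $-\hbar^2\Delta_t+|\lambda-A(t,s)|^2$ plus harmonic oscillators. The new step is to make Planck's constant complex as well. This resembles complex scaling [AC]: the operator remains coercive in almost all of the half plane $\Re\hbar>0$. Analytic hypoellipticity gives an exponentially small bound for real $\hbar$, and the two-constants theorem carries the bound down to much smaller $\hbar$. There it forces almost Gaussian decay along the Treves curve. But at that scale $L$ is close to an operator of Baouendi--Goulaouic type, for which the decay is only exponential. No nonlinear eigenvalue has to be found.

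We do not prove the conjecture of [Tr1] in full. Treves curves confined to a set of higher codimension are covered only when a polarization exists, as it does in the holomorphic case. Also, since the proof is by contradiction, it does not give the Gevrey order of the non-analytic solutions.

Section 2 contains the geometry and Section 3 the analysis. Section 4 gives the consequences above, and an example on a seven-dimensional nilpotent group which shows that they are sharp.

\section{Polarizations and Strata}

Let $\omega=\sum dx_j\wedge d\xi_j$, let $\pi$ be the projection to $\Omega$, and let $\mathcal D$ be the span of the $X_j$. At $\rho\in\Sigma$, the symplectic orthogonal $\mathcal W$ of $T_\rho\Sigma$ has as a basis the Hamilton fields of the symbols $X_j$. We declare this basis orthonormal. Note that $d\pi$ maps $\mathcal W$ isomorphically onto $\mathcal D$. The kernel of $\omega|_\Sigma$ at $\rho$ is $K=\mathcal W\cap T_\rho\Sigma$.

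We say that $\Sigma$ is \emph{polarized} at $\rho_0\in\Sigma'$ if there are analytic canonical coordinates centered at $\rho_0$, with positions $z=(t,\lambda,s,w)$ and momenta $\zeta=(\tau,y,\sigma,w^*)$, such that
\begin{gather}
\Sigma=\{\tau=0,\ \lambda=A(t,s),\ w=w^*=0\},\\
\sum_jX_j(x,\xi)^2=|\tau|^2+|\lambda|^2+\sum_ib_i(w_i^2+w_i^{*2})+O(|(z,\zeta)|^3),\quad b_i>0,\\
\rho_0\text{ is an isolated point of }\Sigma\cap\{s=0\}\cap\pi^{-1}(\pi(\rho_0)).
\end{gather}
Here $A$ is a real polynomial map vanishing to second order at $0$. Each letter stands for a group of variables. We require the group $\lambda$, and at least one of the groups $t$, $w$, to be non-empty. The coordinates need not be homogeneous.

\begin{theorem}
$\Sigma$ is polarized at some point in each of the following cases.

(a) $\Sigma'$ contains an analytic hypersurface of $\Sigma$.

(b) $\Omega\subset\C^m$, the fields are $Z_j+\bar Z_j$ and $i(Z_j-\bar Z_j)$ with $Z_j$ holomorphic, and $\Sigma'\neq\emptyset$.
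\end{theorem}

\begin{remark}
The variables $t$ and $w$ play the part of the variables on which an induced representation acts, and $\lambda$, $s$ the part of its parameters. The lines through $\rho_0$ in the $y$ directions are Treves curves.
\end{remark}

We need two lemmas. Both hold, with the same proofs, in the real analytic and in the holomorphic category. The first extends Martinet's normal form [Ma], which is the case $N=2$ with no variables $p_i,q_i$.

\begin{lemma}
Let $\omega$ be a closed $2$-form on a manifold of dimension $2l$, non-degenerate off a non-empty smooth hypersurface $S$. Then there are coordinates centered at some point of $S$ in which $S=\{u=0\}$ and
\begin{equation}
\omega=\sum_ids_i\wedge d\sigma_i+d(u^N)\wedge dy+\sum_id(u^{r_i}p_i)\wedge dq_i,\qquad 1\le N\le r_i .
\end{equation}
Here $u$ and $y$ are single variables, and the sums may be empty.
\end{lemma}

\begin{proof}
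We use induction on $l$, and we freely shrink the manifold around points of $S$. Define $H_f$ by $\iota_{H_f}\omega=-df$. This is a meromorphic vector field, and its pole order along $S$ is at most the order of vanishing of $\omega^l$. If $u$ is a defining function of $S$, then $H_u$ cannot vanish on $S$, since $du\ne0$. Among all local defining functions choose one for which the pole order of $H_u$ is largest. Call this order $r-1\ge0$.

The field $H_{u^r}=ru^{r-1}H_u$ is regular, annihilates $u$, and is non-zero at some point of $S$. Near that point we write it as $\partial_q$, with $q$ a coordinate. The form
\[
\omega_1=\omega-d(u^r)\wedge dq
\]
is closed and is annihilated by $\partial_q$. So it descends to the space $M_1$ of orbits of $\partial_q$, which has dimension $2l-1$. Off $S$ it has rank $2l-2$. Its kernel is spanned there by the field $V$ with $\iota_V(\text{volume})=\omega_1^{l-1}$. After dividing $V$ by a power of $u$ and moving along $S$, we may assume that $V$ does not vanish. Then $\omega_1$ descends to a closed form $\omega_2$ on the space $M_2$ of orbits of $V$. This form is non-degenerate at each orbit not contained in $S$.

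Lift $V$ so that $Vq=0$. Then $\iota_V\omega=V(u^r)\,dq$. Hence $Vu\ne0$ off $S$, and after moving once more, $Vu$ is $u^j$ times a non-vanishing function. The field $H_q=-V/V(u^r)$ has pole order $r-1+j$. Now $ue^q$ is also a defining function, and its Hamilton field is $e^q(H_u+uH_q)$. The maximality of $r$ therefore gives $j\le1$.

\medskip\noindent{\bf Case 1:} $j=0$. Then $V$ is transversal to $S$, so $\omega_2$ is symplectic. Darboux's theorem gives (2.4) with $N=r$, $y=q$ and no variables $p_i,q_i$. This case always occurs when $l=1$.

\medskip\noindent{\bf Case 2:} $j=1$. Then $V$ is tangent to $S$, and $S$ projects to a hypersurface of $M_2$. By induction, $\omega_2$ has the form (2.4) at some point of it. Denote its defining coordinate by $v$. We have $u=gv$ with $g\ne0$, and $Vg=Vu/v\ne0$. So $g^r$ and $q$ complete the coordinates of $M_2$ to a coordinate system, and
\[
\omega=\omega_2+d(v^rg^r)\wedge dq .
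\]
In these coordinates $H_{v^N}=\partial_y$. Thus $H_v$ has pole order $N-1$, and $N\le r$. Write $g^r=p^0+p$, where $p^0$ is constant and $p$ vanishes at the base point. We may assume that $q$ vanishes there too. Since
\[
d(p^0v^r)\wedge dq=d(v^N)\wedge d\big(\tfrac rNp^0v^{r-N}q\big),
\]
the term with $p^0$ is absorbed by a change of $y$. This gives (2.4).
\end{proof}

At the origin the kernel $K$ of (2.4) is spanned by the $\partial_{p_i}$ and $\partial_{q_i}$, together with $\partial_u$ and $\partial_y$ if $N\ge2$.

\begin{lemma}
Let an inner product on $K$ be given, Hermitian in the holomorphic case. The coordinates in (2.4) can be chosen so that the coordinate vectors spanning $K$ are mutually orthogonal.
\end{lemma}

\begin{proof}
With $\vartheta=dy+\sum(r_i/N)u^{r_i-N}p_i\,dq_i$ we have
\[
\omega=\sum ds_i\wedge d\sigma_i+Nu^{N-1}du\wedge\vartheta+\sum u^{r_i}dp_i\wedge dq_i .
\]
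Let $r$ be one of the $r_i$. Let $\varphi$ be a quadratic form in $u$, $y$ and those $p_i,q_i$ with $r_i\le r$. Then
\begin{align*}
d(u^r\varphi)={}&u^{r-1}(r\varphi+u\varphi_u)\,du+u^r\varphi_y\,\vartheta\\
&+u^r\sum_i\Big(\varphi_{p_i}dp_i+\big(\varphi_{q_i}-\tfrac{r_i}Nu^{r_i-N}p_i\varphi_y\big)dq_i\Big).
\end{align*}
Compare the two formulas, using $r\ge N$ and the fact that $\varphi_{p_i}=\varphi_{q_i}=0$ for $r_i>r$. We find that $H_{u^r\varphi}$ is regular, and that it equals
\[
\sum_{r_i=r}(\varphi_{p_i}\partial_{q_i}-\varphi_{q_i}\partial_{p_i})
\]
modulo a field vanishing to second order at $0$. Its flow preserves $\omega$, $S$ and the origin, so it carries normal coordinates to normal coordinates.

Let $K_r$ be the span of the $\partial_{p_i},\partial_{q_i}$ with $r_i=r$. These flows allow us to add arbitrary vectors of $K_r$ to $\partial_u$, to $\partial_y$, and to the $\partial_{p_i},\partial_{q_i}$ with $r_i<r$. They also allow any symplectic change of basis in $K_r$. Starting with the largest $r$, we make all those vectors orthogonal to $K_r$, omitting $\partial_u,\partial_y$ if $N=1$. In each $K_r$ we then choose a symplectic basis which is orthogonal. One exists by the normal form of a skew matrix under orthogonal, respectively unitary, congruence. Finally, if $N\ge2$, a substitution $y\mapsto y+au$ makes $\partial_u$ orthogonal to $\partial_y$.
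\end{proof}

\begin{proof}[Proof of Theorem 2.1]
Let $\mathcal V=T\Sigma\cap\ker d\pi$. This space is isotropic and $\mathcal V\cap K=0$.

\medskip\noindent{\bf Claim:} There are $\rho_0\in\Sigma'$ and coordinates $(t,y,s,\sigma)$ on $\Sigma$, centered at $\rho_0$, such that
\begin{equation}
\omega|_\Sigma=\sum dA_i(t,s)\wedge dy_i+\sum ds_i\wedge d\sigma_i
\end{equation}
with $A$ as in (2.1). Moreover, at $\rho_0$ the vectors $\partial_t,\partial_y$ are an orthonormal basis of $K$, and $ds$ is injective on $\mathcal V$.

\medskip\noindent{\bf Case 1:} $\Sigma'$ has interior points. Take for $\rho_0$ an interior point near which the rank of $\omega|_\Sigma$ is constant. Darboux's theorem gives (2.5) with $A=0$ and no variables $t$. A linear change of $y$ makes the $\partial_y$ orthonormal. The image of $\mathcal V$ in the symplectic space $T\Sigma/K$ is isotropic, so some Lagrangian subspace meets it trivially. A linear symplectic change of $(s,\sigma)$ makes this subspace $\{ds=0\}$. We note that $K\ne\mathcal W$ here. Otherwise the Levi form would vanish near $\rho_0$ and $\mathcal D$ would be involutive.

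\medskip\noindent{\bf Case 2:} (a) holds and $\Sigma'$ has no interior. Near a generic point of the hypersurface $S\subset\Sigma'$, the determinant in (1.2) is a power of a defining function times a unit. So $\Sigma'=S$ there. The distribution $\widehat{\mathcal D}=d\pi^{-1}(\mathcal D)$ on $\Sigma$ is bracket generating, so it is not tangent to $S$ along an open subset of $S$. After shrinking, it is nowhere tangent to $S$.

Apply Lemmas 2.2 and 2.3. If $N\ge2$, take $(u,p)$ as the group $t$ and $(y,q)$ as the group $y$. If $N=1$, take $p$ as $t$ and $q$ as $y$, and add the pair $(u,y)$ of (2.4) to $(s,\sigma)$. After rescaling we have (2.5) with $\partial_t,\partial_y$ orthonormal. Both groups are non-empty, because $K\ne0$.

If $N\ge2$, the injectivity of $ds$ is arranged as in Case 1. Let $N=1$, and return to the notation of (2.4). We have $\partial_y\notin\mathcal V+K$. Otherwise $du=-\omega(\partial_y,\cdot)$ would vanish on $\widehat{\mathcal D}$, since $\omega(\mathcal V,\widehat{\mathcal D})=0$. Hence $\mathcal V\cap\{du=0\}$ projects injectively onto an isotropic subspace of the $(s,\sigma)$ space. A linear symplectic change of $(s,\sigma)$ now makes $(du,ds)$ injective on $\mathcal V$.

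\medskip\noindent{\bf Case 3:} (b) holds and $\Sigma'$ has no interior. Identify $T^*\Omega$ with the holomorphic cotangent bundle. Then $\Sigma$ is a complex manifold, $\omega|_\Sigma$ is the real part of a closed holomorphic form, and the inner product on $K$ is the real part of a Hermitian one. The set $\Sigma'$ is the zero set of a holomorphic function and is not empty, so it is a complex hypersurface. We repeat Case 2 over $\C$ and take real parts. The claim is proved.

\medskip
Let $\Sigma_0$ be the manifold (2.1), with $(p-\dim K)/2$ variables $w$. It has the same dimension and codimension as $\Sigma$. By (2.5), our coordinates give a diffeomorphism $\kappa_0:\Sigma\to\Sigma_0$ which respects the restrictions of $\omega$ and of $\sum dz_j\wedge d\zeta_j$.

The orthogonal complement of $K$ in $\mathcal W$ is symplectic. It has an orthonormal basis $e_i,e_i'$ whose only non-zero symplectic products are $\omega(e_i,e_i')=b_i>0$. Extend $d\kappa_0(\rho_0)$ by
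\[
e_i\mapsto\sqrt{b_i}\,\partial_{w_i},\qquad e_i'\mapsto\sqrt{b_i}\,\partial_{w_i^*}.
\]
The resulting map is injective and preserves $\omega$. By Witt's theorem it extends to a linear symplectic map $T$ of the whole tangent space.

Next we extend $\kappa_0$ to a canonical transformation $\kappa$ with derivative $T$. This is the Darboux--Givental theorem [AG], and we recall why the derivative can be prescribed. Extend $\kappa_0$ to any analytic diffeomorphism with derivative $T$. The two symplectic forms then agree at $\rho_0$ and have the same pull-back to $\Sigma$. The homotopy formula normal to $\Sigma$ writes their difference as $d\alpha$, where $\alpha$ vanishes at the points of $\Sigma$ and to second order at $\rho_0$. So Moser's isotopy fixes $\Sigma$ pointwise and has derivative $I$ at $\rho_0$.

Now (2.1) holds, and (2.3) follows from the injectivity of $ds$ on $\mathcal V$. The quadratic part of $\sum X_j(x,\xi)^2$ at $\rho_0$ is $\sum_e\omega(e,\cdot)^2$, the sum being over any orthonormal basis of $\mathcal W$. This gives (2.2).
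\end{proof}

\section{Bounds for the Model Operator}

In order to include the Kohn Laplacian, we consider
\begin{equation}
P=-\sum_{j=1}^pX_j^2+R
\end{equation}
acting on $\C^d$-valued functions. Here $R$ is a first order differential operator with analytic matrix coefficients and principal symbol $R_1$. Let $\Tr^+$ be the sum of the positive eigenvalues of $(i\{X_j,X_k\})$. At a point where (2.2) holds, $\Tr^+=\sum b_i$.

\medskip\noindent{\bf Assumptions:} One of the following holds.

(I) $R=\sum f_jX_j+f_0$ with analytic matrices $f_j$.

(II) On $\Sigma$ the matrix $R_1+\Tr^+$ is Hermitian and positive definite, and each point has a neighborhood $U$ in which $P$ has a bounded right inverse $G:L^2(U)\to L^2(U)$.

\medskip
Such a right inverse exists under (I) as well. This follows from the Lax--Milgram lemma, since $\|\phi\|\le C\operatorname{diam}(U)\|X_1\phi\|$ for $\phi\in C_0^\infty(U)$ and $U$ small.

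\begin{theorem}
If $\Sigma$ is polarized at $\rho_0$, then every neighborhood of $\pi(\rho_0)$ contains an open set on which $Pu=0$ has a non-analytic $L^2$ solution.
\end{theorem}

We first state the facts from analytic microlocal analysis that will be used; see [Sj1], [HS], [Mz]. Let $\hbar$ run through a sequence tending to $0$. A family $u=(u_\hbar)$ is \emph{tempered} if its norm in some Sobolev space is $O(\hbar^{-k})$ for some $k$. A quantity is \emph{negligible} if it is $O(e^{-a/\hbar})$ for some $a>0$; for functions we mean the $L^2$ norm. Let $\phi_\rho$ be the normalized Gaussian coherent state at $\rho\in\R^{2n}$. The microsupport $\MS(u)$ is the complement of the set of points near which $\langle u,\phi_\rho\rangle$ is uniformly negligible. It is unchanged if the width of the Gaussians is altered by bounded factors.

\medskip
(M1) Let $T_V=(2\pi\hbar)^{-n}\int_V\langle\cdot,\phi_\rho\rangle\phi_\rho\,d\rho$. Then $T_V+T_{V^c}=I$ and $\MS(T_Vu)\subset\overline V\cap\MS(u)$.

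(M2) Off the zero section, $\MS(u)\subset\MS(Pu)\cup\Sigma$.

(M3) An analytic symbol at $0$ is a formal series
\[
a=\sum a_{k\alpha\beta}\hbar^kz^\alpha\zeta^\beta,\qquad|a_{k\alpha\beta}|\le C^{1+k+|\alpha|+|\beta|}k! .
\]
These symbols form an algebra under composition. In a small ball $W$ about $0$ they act on tempered families, modulo families with no microsupport in $W$, and they do not enlarge the microsupport. There is $\delta_0>0$ such that, if $\hbar J$ stays in a compact subset of $(0,\delta_0)$, the action of $a$ is given by the differential operator
\begin{equation}
\sum_{k+|\alpha|+|\beta|\le J}a_{k\alpha\beta}\hbar^kz^\alpha(\hbar D_z)^\beta .
\end{equation}
Indeed, the symbol of (3.2) differs negligibly from a realization of $a$ on a fixed complex neighborhood of $0$. Away from $0$ its growth is dominated by the Gaussian $\phi_\rho$, $\rho\in W$, when $\delta_0$ is small.

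(M4) (Egorov's theorem.) Let $\kappa$ be an analytic canonical transformation with $\kappa(\rho_0)=0$, and let $W$ be small. There is an operator $F$ taking tempered families to families polynomially bounded in $L^2$, with $\MS(Fu)=\kappa(\MS(u))$ in $W$. Every tempered family equals in $W$ some $Fu$, where $u\in C_0^\infty(U)$ has all derivatives polynomially bounded. In $W$, $F$ intertwines each semiclassical differential operator with analytic coefficients with an analytic symbol, and the principal symbols correspond under $\kappa$. (One takes the FBI transform attached to $\kappa$, followed by the adjoint Bargmann transform.)

\medskip
We apply (M4) to the polarizing coordinates. Let $Y_1,\dots,Y_p$ be the operators
\begin{equation}
\hbar D_{t_i},\qquad\lambda_i-A_i(t,s),\qquad\sqrt{b_i}\,w_i,\qquad\sqrt{b_i}\,\hbar D_{w_i}.
\end{equation}
Their symbols generate the ideal of $\Sigma$. So $-i\hbar X_j$ becomes $\sum_ke_{jk}Y_k+\hbar e_j$, with analytic symbols $e_{jk},e_j$. After squaring and commuting, $\hbar^2P$ becomes
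\begin{equation}
Q=\sum_{j,k}Y_jA_{jk}Y_k+\hbar\sum_{j\ge1}B_jY_j+\hbar B_0+\hbar^2B',
\end{equation}
with analytic symbols as coefficients. By (2.2), the constant term of $A_{jk}$ is $\delta_{jk}$. Under (I), $B_0=0$. Under (II), the constant term $B_0(0)$ of $B_0$ is $R_1(\rho_0)$.

We now separate Planck's constant from the scale on which we localize. Fix a small $r>0$. For small $h>0$, let $M$ be the least multiple of $4$ with $hM\ge r^2$. Let $E_j$ be the space of $\C^d$-valued polynomials of degree at most $j$, multiplied by $e^{-|z|^2/2h}$. Let $\Pi_j$ be the orthogonal projection onto $E_j$. Then
\begin{equation}
\|z_iu\|,\ \|hD_iu\|\le\sqrt{2h(j+1)}\,\|u\|,\qquad u\in E_j .
\end{equation}
The space $E_j$ corresponds to the ball $|\rho|^2\le2hj$, in the following sense. Fix $\delta>0$, and let $hj$ be bounded. With Planck's constant $h$, the operator $T_{\{|\rho|^2>2hj+\delta\}}\Pi_j$ is negligible. So is $(I-\Pi_j)\phi$, if $\phi$ is a normalized Gaussian of width comparable to $\sqrt h$ centered in $|\rho|^2<2hj-\delta$. Both facts are read off from the Bargmann representation, where $E_j$ consists of the polynomials of degree at most $j$.

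Put
\[
\eps=\frac1{100},\qquad\beta=\frac{1-3\eps/4}{1-\eps}>1,\qquad\Gamma=\Big\{c\in\C:\ 0<|c|<2,\ |\arg c|<\frac\pi{2\beta}\Big\}.
\]
For $c\in\Gamma$ we define an operator $Q_c$ as follows. Replace each coefficient in (3.4) by its truncation (3.2) with $J=M/4$. Replace $w$ and $\hbar D_w$ by $c^{1/2}w$ and $c^{1/2}hD_w$. Everywhere else, put $\hbar=ch$.

Then $Q_c$ is holomorphic in $c$. For small $h$ it is a polynomial in $z,D_z$ of degree at most $M/2$. For $\frac12\le c\le1$, a dilation in $w$ by the factor $\sqrt c$ conjugates $Q_c$ to a realization of $Q$ in $W$ with Planck's constant $ch$. We take $r$ small enough for this, and so that $W$ contains the ball of radius $3r$.

\begin{lemma}
If $r$ is small enough, then for small $h$, $c\in\Gamma$ and $u\in E_M$,
\begin{equation}
\|Q_cu\|\le C\|u\|,\qquad|ch|^2\|u\|^2\le C|\langle Q_cu,u\rangle| .
\end{equation}
Moreover, with $g=e^{-|s|^2/2h}$,
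\begin{equation}
h^2\|gu\|\le C\|gQ_1u\| .
\end{equation}
\end{lemma}

\begin{proof}
For $k\le M/4$ we have $k!\,|\hbar|^k\le r^{2k}$. By (3.5), each truncated coefficient therefore differs from its constant term by an operator of norm $O(r)$ on $E_{3M/2}$. This gives the first bound in (3.6).

Let $\theta=\arg c$. Each $Y_j$ is a constant multiple of a symmetric operator. Let $N_1$, $N_2$, $N_3$ be the sums of $\|Y_ju\|^2$ over the first kind, the second kind, and the last two kinds of operators in (3.3). Put $N=N_1+N_2+N_3$. Then
\[
\sum_j\langle Y_j^2u,u\rangle=e^{2i\theta}N_1+N_2+e^{i\theta}N_3,
\]
and so
\begin{equation}
\Re\,e^{-i\theta}\Big\langle\Big(\sum Y_j^2+\hbar B_0(0)\Big)u,u\Big\rangle=(N_1+N_2)\cos\theta+N_3+|\hbar|\langle B_0(0)u,u\rangle .
\end{equation}
Here $\cos\theta$ is bounded below on $\Gamma$, and $N_3\ge|\hbar|\sum b_i\|u\|^2$. The other terms of $\langle Q_cu,u\rangle$ are bounded by
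\begin{equation}
C\big(rN+|\hbar|\,\|u\|N^{1/2}+|\hbar|^2\|u\|^2\big),
\end{equation}
plus $Cr|\hbar|\,\|u\|^2$ in case (II).

In case (II), (3.8) is at least $C^{-1}(N+|\hbar|\,\|u\|^2)$, and the other terms are absorbed. In case (I), (3.8) is at least $C^{-1}N$, and we claim that $|\hbar|\,\|u\|\le CrN^{1/2}$. If there is a variable $w$, this follows for small $h$ from the bound on $N_3$. Otherwise there is a variable $t_1$, and
\[
\|u\|^2\le2\|t_1u\|\,\|D_{t_1}u\|\le Cr\|u\|\,\|D_{t_1}u\| .
\]
So (3.9) is absorbed again. This proves (3.6).

For (3.7), note that $g$ commutes with every $Y_j$. Conjugation by $g$ only replaces $hD_s$ by $hD_s-is$ in the coefficients. The spaces $gE_j$ consist of polynomials times another Gaussian, and they satisfy (3.5) with a larger constant. The same argument thus applies to $gQ_1g^{-1}$ on $gE_M$.
\end{proof}

From now on $r$ is fixed. Let $U$ be a small ball about $x_0=\pi(\rho_0)$. In the next two lemmas we suppose, contrary to Theorem 3.1, that
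\begin{equation}
\text{all $L^2$ solutions of $Pu=0$ on open subsets of $U$ are analytic.}
\end{equation}
The first lemma makes (3.10) microlocal. The use of a weight that commutes with the $Y_j$ goes back to Sj\"ostrand [Sj2].

\begin{lemma}
Assume (3.10). If $v$ is tempered and $0\notin\MS(Qv)$, then $0\notin\MS(v)$.
\end{lemma}

\begin{proof}
In this proof $h=\hbar$. By (3.10) and Baire's theorem, solutions in a ball $B\subset U$ satisfy $|\partial^\alpha u|\le C^{|\alpha|+1}\alpha!\,\|u\|_{L^2(B)}$ on each smaller ball. We deduce:

\medskip
$(*)$ If $u$ is polynomially bounded in $L^2(B)$ and $Pu$ is negligible in $L^2(B)$, then $\MS(u)$ lies in the zero section over $B$.
\medskip

\noindent Indeed, $u-G(1_BPu)$ is a solution in $B$ which differs negligibly from $u$.

Write $v=Fu$ in $W$ as in (M4), and let $f=Pu$. We identify points near $\rho_0$ with their images under $\kappa$. Then $\rho_0\notin\MS(f)$. Choose a closed ball $V$ about $\rho_0$, of radius less than $r$, which misses $\MS(f)$. By (2.3) we may assume that $\rho_0$ is the only point of $V\cap\Sigma\cap\{s=0\}$ over $x_0$. By compactness there is a ball $B\Subset U$ about $x_0$ such that the compact set
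\[
V'=\partial V\cap\Sigma\cap\pi^{-1}(\overline B)
\]
does not meet $\{s=0\}$.

The operator $T_{B\times\R^n}$ is multiplication by a function $\chi$, the convolution of $1_B$ with a Gaussian. Let $u_1=G(\chi f)$. Then $P(u-u_1)$ is negligible near $x_0$, and $Pu_1$ is negligible on compact subsets of $U\setminus\overline B$. Also $\MS(Pu_1)$ misses $V$, by (M1). So $(*)$ and (M2) give
\[
\rho_0\notin\MS(u-u_1),\qquad\MS(u_1)\cap\partial V\subset V' .
\]

Let $v_1=\Pi_MT_VFu_1$. It differs negligibly from $T_VFu_1$. Thus it agrees with $Fu_1$ microlocally in the interior of $V$, and $\MS(v_1)\subset V\cap\MS(u_1)$. It follows that $\MS(Q_1v_1)\cap W\subset V'$. Since $Q_1v_1\in E_{2M}$, its part outside the ball of radius $3r$ is negligible. Hence $Q_1v_1$ differs negligibly from $T_{V''}Q_1v_1$, where $V''$ is a compact neighborhood of $V'$ that misses $\{s=0\}$.

But $gT_{V''}$ is negligible. So $gQ_1v_1$ is negligible, and by (3.7) so is $gv_1$. Then $v_1$ is negligible on $\{|s|<\delta\}$ for small $\delta$. Therefore $\rho_0$ is not in $\MS(v_1)$, nor in $\MS(u_1)$, nor in $\MS(u)$.
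\end{proof}

\begin{lemma}
Assume (3.10). There is $a>0$ such that for small $h$, $0<c<\frac12$ and $u\in E_M$,
\begin{equation}
\|\Pi_0u\|\le\frac C{(ch)^2}\Big(\|\Pi_{M/2}Q_cu\|+e^{-ac^\beta/h}\|u\|\Big).
\end{equation}
\end{lemma}

\begin{proof}
By (3.6), $\Pi_MQ_c$ is invertible on the finite dimensional space $E_M$. Its inverse $G_c$ is holomorphic in $c\in\Gamma$, and $\|G_c\|\le C|ch|^{-2}$. Put
\[
\Phi(c)=(ch)^2\,\Pi_0G_c(\Pi_M-\Pi_{M/2}).
\]
This is a holomorphic function on $\Gamma$, bounded uniformly in $h$.

\medskip\noindent{\bf Claim:} There is $a_0>0$ such that $\|\Phi(c)\|\le e^{-a_0/h}$ for $\frac12\le c\le1$ and small $h$.

\medskip
If not, there is a sequence $h\to0$, with $c=c(h)\in[\frac12,1]$ and unit vectors $f\in E_M\ominus E_{M/2}$, along which $\Pi_0G_cf$ is not negligible. The family $v=G_cf$ is tempered, and $Q_cv=f+(I-\Pi_M)Q_cv$ is orthogonal to $E_{M/2}$. So $Q_cv$ has negligible products with all Gaussians of width comparable to $\sqrt h$ centered near $0$. After the dilation in $w$, this says that $0\notin\MS(Qv)$ for Planck's constant $\hbar=ch$. By Lemma 3.3, $0\notin\MS(v)$. Hence $\Pi_0v$ is negligible, a contradiction.

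\medskip
Let $\nu(c)$ be the harmonic measure of $[\frac12,1]$ in $\Gamma\setminus[\frac12,1]$. The map $c\mapsto c^\beta$ takes $\Gamma$ onto a half disc. So Hopf's lemma gives $\nu(c)\ge C^{-1}c^\beta$ for $0<c<\frac12$. Since $\log\|\Phi\|$ is subharmonic, for these $c$ we get
\[
\|\Phi(c)\|\le Ce^{-a_0\nu(c)/h}\le Ce^{-ac^\beta/h}.
\]
Now (3.11) follows from (3.6) and the identity
\[
u=G_c\Pi_{M/2}Q_cu+G_c(\Pi_M-\Pi_{M/2})Q_cu .\qedhere
\]
\end{proof}

So far we have not used that $\rho_0$ lies in $\Sigma'$. We use it now, by giving $\lambda_1$ an imaginary value as in [H] and [Ch]. The next lemma does not depend on (3.10).

\begin{lemma}
Let $c=h^{1-\eps}$. For small $h$ there is $u\in E_M$ with
\[
\|\Pi_0u\|\ge C^{-1},\qquad\|u\|\le e^{Ch^{-\eps/2}},\qquad\|\Pi_{M/2}Q_cu\|\le e^{-h^{-\eps}+Ch^{-\eps/2}} .
\]
\end{lemma}

\begin{proof}
We have $\hbar=h^{2-\eps}$. Let $\Lambda=\lceil h^{-\eps}\rceil$. Let $\mu^2$, with $\mu\ge0$, be the least eigenvalue of $\sum b_i+B_0(0)$, and let $\mathbf e\in\C^d$ be a unit eigenvector for it. Introduce new variables by
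\begin{gather*}
t=\sqrt\hbar\,\Lambda^2t',\qquad s=\sqrt\hbar\,s',\qquad w=\sqrt h\,w',\\
\lambda_1=\sqrt\hbar\,(i\mu+\lambda_1'/\Lambda),\qquad\lambda_j=\sqrt\hbar\,\lambda_j'/\Lambda^2\quad(j>1).
\end{gather*}
Split a multi-index as $\alpha=(\alpha',\alpha'')$, with $\alpha'$ corresponding to $\lambda$. Let $\psi_{\alpha''}$ be the standard Hermite functions. If $\varphi$ is a polynomial times $e^{-|z|^2/2h}$, define
\begin{equation}
f_\alpha(\varphi)=\frac1{\sqrt{\alpha'!}}\,\partial_{\lambda'}^{\alpha'}\Big|_{\lambda'=0}\int\varphi(z)\,\psi_{\alpha''}(t',s',w')\,dt'\,ds'\,dw' .
\end{equation}
Differential operators with polynomial coefficients act on these functionals by transposition. The $f_\alpha$ form a Fock basis. In the variables $t',s',w'$ we have the usual annihilation and creation operators. In the variable $\lambda_j'$ they are $\lambda_j'$ and $-\partial/\partial\lambda_j'$, which act by the same formulas.

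On finite sums $f=\sum v_\alpha f_\alpha$, $v_\alpha\in\C^d$, we use the norm $\|f\|_*=\sum e^{|\alpha|}|v_\alpha|$. Let $\mathcal F_k$ be the space of sums over $|\alpha|\le k$, and let $\pi_k$ be the truncation to $\mathcal F_k$. On $\mathcal F_k$ the creation and annihilation operators have norm at most $C\sqrt{k+1}$.

Give weight $1$ to each position and momentum operator in $Q_c$, and weight $2$ to $\hbar$. Since $A$ vanishes to second order, the terms of weight $2$ add up to $\hbar$ times
\[
\Lambda^{-4}|D_{t'}|^2+(i\mu+\lambda_1'/\Lambda)^2+\Lambda^{-4}\sum_{j>1}\lambda_j'^2+\sum b_i(D_{w_i'}^2+w_i'^2)+B_0(0).
\]
We write $\hbar^{-1}Q_c=Q^0+Q'$, where
\[
Q^0=H+\frac{2i\mu\lambda_1'}\Lambda+\frac{\lambda_1'^2}{\Lambda^2},\qquad H=\sum b_i(D_{w_i'}^2+w_i'^2)+B_0(0)-\mu^2 .
\]

Each position or momentum operator is a combination of $1$ and the creation and annihilation operators, with coefficients $O(\sqrt\hbar\Lambda^2)$. By the bounds in (M3), the terms of weight $j$ in $Q_c$ have total norm at most
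\[
\big(C\sqrt\hbar\,\Lambda^2\sqrt{\Lambda+j}\big)^j
\]
on $\mathcal F_{\Lambda+2}$. Only weights $j\le M$ occur, and for these the bracket is $O(h^{1/2-3\eps})$. Summing over $j\ge3$, we obtain
\begin{equation}
\|Q'f\|_*\le C\big(\Lambda^{-3}+\sqrt\hbar\,\Lambda^8\big)\|f\|_*\le C\Lambda^{-3}\|f\|_*,\qquad f\in\mathcal F_{\Lambda+2}.
\end{equation}

Next, $Q^0$ has a right inverse $J:\mathcal F_\Lambda\to\mathcal F_{\Lambda+2}$ of norm at most $C\Lambda^2$. To see this, note that $H$ is diagonal in a suitable basis of $\C^d$ and commutes with $\lambda_1'$. Its non-zero eigenvalues are bounded away from $0$. Also $\lambda_1'/\Lambda$ maps $\mathcal F_{\Lambda+2}$ to itself with norm $O(\Lambda^{-1/2})$. So on the range of $H$ we can invert $Q^0$ by a Neumann series. On the kernel of $H$,
\[
Q^0=(\lambda_1'/\Lambda)(2i\mu+\lambda_1'/\Lambda).
\]
The annihilation operator $\lambda_1'$ has a right inverse of norm at most $e$ which raises the degree by one. If $\mu=0$ we apply it twice. If $\mu>0$ we apply it once, and invert the second factor by a Neumann series.

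By (3.13), $J\pi_\Lambda Q'$ has norm $O(\Lambda^{-1})$ on $\mathcal F_{\Lambda+2}$. So the equation
\[
f=f_0\mathbf e-J\pi_\Lambda Q'f
\]
has a solution $f\in\mathcal F_{\Lambda+2}$, with $\|f-f_0\mathbf e\|_*\le C/\Lambda$. Since $Q^0(f_0\mathbf e)=0$,
\begin{equation}
Q_cf=\hbar(I-\pi_\Lambda)Q'f=\sum_{\Lambda<|\alpha|\le M}v_\alpha f_\alpha,\qquad\sum|v_\alpha|\le e^{-\Lambda}.
\end{equation}

We take $u=\Pi_Mf$. By this we mean the element of $E_M$ whose Hermite coefficients are the values of $f$ on the real orthonormal Hermite basis. Since $Q_c$ has degree at most $M/2$, we have $\Pi_{M/2}Q_cu=\Pi_{M/2}Q_cf$.

It remains to estimate (3.12). Let $\varphi\in E_M$ be scalar with $\|\varphi\|=1$, and let $|\alpha|\le M$. By (3.5), $\partial_\lambda^{\alpha'}\varphi$ lies in $E_{2M}$ and has norm at most $(C/h)^{|\alpha'|}$. By (3.5), Sobolev's inequality and Taylor's series, each $\psi\in E_{2M}$ satisfies
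\[
|\psi(z)|\le Ch^{-n}e^{C|\Im z|/h}\|\psi\|\qquad\text{for }|\Im z|\le1 .
\]
In (3.12) we have $|\Im z|=\mu\sqrt\hbar$, and $\sqrt\hbar/h=h^{-\eps/2}$. Also $\|\psi_{\alpha''}\|_{L^1}\le C(1+|\alpha|)^n$. Thus
\[
|f_\alpha(\varphi)|\le Ch^{-2n}\big(Ch^{-\eps/2}/\Lambda\big)^{|\alpha'|}e^{Ch^{-\eps/2}}\le e^{C'h^{-\eps/2}} .
\]
Together with (3.14), this gives the two upper bounds of the lemma.

Finally let $\varphi_0=e^{-|z|^2/2h}$, so that $\|\varphi_0\|\le1$. In the new variables $\varphi_0$ tends to $e^{-|w'|^2/2}$ as $h\to0$. For complex $\lambda'$ and real $t',s',w'$ it is bounded by $Ce^{c|\lambda'|^2}$. Hence $f_0(\varphi_0)$ has a positive limit, and Cauchy's inequalities give $|f_\alpha(\varphi_0)|\le C(1+|\alpha|)^n$. So $f(\varphi_0)=f_0(\varphi_0)\mathbf e+O(1/\Lambda)$, which gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem 3.1]
Assume (3.10). Insert the function of Lemma 3.5 into (3.11), with $c=h^{1-\eps}$. By the choice of $\beta$ we have $c^\beta/h=h^{-3\eps/4}$. Thus
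\[
1\le Ch^{-4}e^{Ch^{-\eps/2}}\big(e^{-h^{-\eps}}+e^{-ah^{-3\eps/4}}\big),
\]
which is false for small $h$.
\end{proof}

A real analytic subset of codimension at most one contains an analytic hypersurface. Theorems 2.1 and 3.1 therefore give our main result.

\begin{theorem}
Let $X_1,\dots,X_p$ be linearly independent, bracket generating, real analytic vector fields on $\Omega$. Let $P$ be their sum of squares, or any operator (3.1) satisfying (I) or (II). If $P$ is analytic hypoelliptic in $\Omega$, then its characteristic manifold is symplectic outside an analytic subset of codimension at least two.
\end{theorem}

\section{Examples and further remarks}

We will use the following known result [Tr1], [T], [M2], [Sj2]. An operator satisfying (I), with $d=1$, is microlocally analytic hypoelliptic at each point of $\Sigma\setminus\Sigma'$.

We begin with vector fields that need not be independent.

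\begin{theorem}
Let $L$ be the sum of the squares of finitely many real analytic, bracket generating vector fields on a connected open set $\Omega\subset\R^n$. Let $p$ be the largest dimension of their span, and let $\Omega_0$ be the dense open set where it is attained. Suppose that $p$ is not divisible by $4$, or that $n\le p+2$. Then the following are equivalent.

(a) $L$ is analytic hypoelliptic in some non-empty open set.

(b) $\Sigma$ is empty or symplectic over some non-empty open subset of $\Omega_0$.

If $4\nmid p$, then (b) holds only when $p=n$, or when $p=n-1$ and the fields span a contact structure at some point.
\end{theorem}

\begin{proof}
Locally in $\Omega_0$, choose a frame $X_1,\dots,X_p$ of the span such that the principal symbol of $-L$ is $\sum X_j(x,\xi)^2$. Then $-L$ satisfies (I). So (b) implies (a). Assume (a). Then $L$ is analytic hypoelliptic in a small ball $B\subset\Omega_0$, and by Theorem 3.6 the set $\Sigma'$ has codimension at least two over $B$. We may suppose $p<n$.

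\medskip\noindent{\bf Case 1:} $n\le p+2$. If $\Sigma'$ met every fiber over $B$, then, being conic, it would have dimension at least $n+1$. But $\dim\Sigma\le n+2$. So some fiber misses $\Sigma'$, and then the nearby fibers do too. This is (b).

\medskip\noindent{\bf Case 2:} $4\nmid p$ and $n\ge p+2$. We show that this cannot occur. If $p$ is odd, then $\Sigma'=\Sigma$. If $p\equiv2\pmod4$, the Pfaffian of the Levi form has odd degree $p/2$ in $\xi$. So it vanishes identically or takes both signs. As $\Sigma$ is connected over $B$, the zero set has codimension at most one. Both alternatives contradict Theorem 3.6. This also proves the last statement.
\end{proof}

\begin{remark}
The hypothesis on $p$ always holds when $n\le6$. For left invariant fields on a Lie group, the theorem says that under this hypothesis $L$ is analytic hypoelliptic if and only if $\Sigma'$ is empty. The group need not be nilpotent.
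\end{remark}

For holomorphic vector fields the answer is complete, in every dimension and rank.

\begin{theorem}
Let $Z_1,\dots,Z_k$ be linearly independent, bracket generating holomorphic vector fields on $\Omega\subset\C^m$. Then $\sum Z_j\bar Z_j$ is analytic hypoelliptic in $\Omega$ if and only if $k=m$, or $k=m-1$ and the $Z_j$ span a holomorphic contact structure on all of $\Omega$.
\end{theorem}

\begin{proof}
The operator $4\sum Z_j\bar Z_j$ is the sum of the squares of the real fields in Theorem 2.1(b). By Theorems 2.1 and 3.1 and the result quoted above, it is analytic hypoelliptic exactly when $\Sigma'$ is empty. The fibers of $\Sigma$ are copies of $\C^{m-k}\setminus\{0\}$. On each of them, $\Sigma'$ is the zero set of the homogeneous polynomial $\det(\langle\xi,[Z_i,Z_j]\rangle)$. This set is not empty if $m-k\ge2$. If $m-k=1$, its emptiness is the contact condition.
\end{proof}

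Next we turn to the Kohn Laplacian.

\begin{theorem}
Let $\mathcal M$ be a connected real analytic CR manifold of hypersurface type, with an analytic Hermitian metric, satisfying condition $Y(q)$. Suppose that the Levi determinant vanishes on a real analytic hypersurface of $\mathcal M$. Then $\square_b$ is not analytic hypoelliptic on $(0,q)$-forms. In particular this is so if the Levi form has different signatures, up to overall sign, at two points where it is non-degenerate.
\end{theorem}

\begin{proof}
In a local orthonormal frame,
\[
\square_b=-\tfrac12\sum(Z_j\bar Z_j+\bar Z_jZ_j)+R ,
\]
which has the form (3.1). Let $\ell_j$ be the Levi eigenvalues at a characteristic covector. With the appropriate sign convention, $R_1+\Tr^+$ is Hermitian with eigenvalues
\[
\sum_{j\in I}\max(\ell_j,0)+\sum_{j\notin I}\max(-\ell_j,0),\qquad|I|=q ;
\]
see [BeG]. Condition $Y(q)$ says that these are positive on all of $\Sigma$. It also implies the bracket condition, and Kohn's estimate [FK]
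\[
\|\phi\|_{1/2}^2\le C(\langle\square_b\phi,\phi\rangle+\|\phi\|^2).
\]
For forms with small support this gives $\|\phi\|\le C\|\square_b\phi\|$, and hence a local right inverse on $L^2$. So (II) holds, and Theorem 3.6 applies. For the last statement, note that an analytic set of codimension at least two does not disconnect $\mathcal M$.
\end{proof}

For instance, Theorem 4.3 applies with $q=1$ near the origin of
\[
\Im z_6=|z_1|^2+|z_2|^2-|z_3|^2-|z_4|^2+|z_5|^2\Re z_5+\cdots,
\]
whatever the analytic terms of order four and higher may be.

It is known that a set $\Sigma'$ of codimension two is compatible with analytic hypoellipticity. This happens for the sum of squares on $\Im z_2=|z_1|^4$; see [Sj2], [GS]. In the next example $\Sigma'$ has codimension two and meets every fiber. So Theorem 4.1 fails in the first case it excludes, $p=4$ and $n=7$.

\begin{example}
On $\C^3\times\R$, with coordinates $(x,y,z,t)$, let $\mathcal D$ be the common kernel of
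\[
\alpha_1=dz-y\,dx,\qquad\alpha_2=dt-\Re(y^2dx)-\Im(\bar x\,dx).
\]
Let $X_1,\dots,X_4$ be the lifts to $\mathcal D$ of the real coordinate fields in $x$ and $y$. They generate a seven-dimensional nilpotent Lie algebra, and they are left invariant for a group structure on $\R^7$. At the covector $\Re(\theta\alpha_1)+\tau\alpha_2$, the Pfaffian of the Levi form is $\pm|\theta+2\tau y|^2$. Thus $\Sigma'$ meets every fiber in a punctured line.

Nevertheless $L=\sum X_j^2$ is analytic hypoelliptic. We use the following theorem of Albano and Bove [AB]; see also [Sj2] and [BC, \S1]. Suppose that an analytic function $\Psi\ge0$ vanishes only at $\rho_0$, and that each $\{\Psi,X_j\}$ is a combination of the symbols $X_k$ with analytic coefficients. Then $L$ is microlocally analytic hypoelliptic at $\rho_0$.

By left invariance and the symmetry $\xi\mapsto-\xi$, it suffices to treat the point $\rho_0$ over the origin with $\theta=0$, $\tau=1$. The distribution $\mathcal D$ is preserved by the translations in $z$ and $t$, and by the maps
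\begin{align*}
(x,y,z,t)&\mapsto(x+b,\ y,\ z,\ t+\Im(\bar bx)),\\
(x,y,z,t)&\mapsto(x,\ y+b,\ z+bx,\ t+\Re(2bz+b^2x)),\\
(x,y,z,t)&\mapsto(\bar a^2x,\ ay,\ a\bar a^2z,\ |a|^4t),
\end{align*}
where $a,b\in\C$, $a\ne0$. Let $J_1,\dots,J_9$ be the symbols of the infinitesimal generators, and put
\[
\Psi=\sum_jX_j^2+\sum_k\big(J_k-J_k(\rho_0)\big)^2 .
\]
The condition on the brackets holds because the generators preserve $\mathcal D$.

Suppose that $\Psi=0$ at some point. The translations give $\theta=0$ and $\tau=1$. The first family then gives $y^2=2i\bar x$, and the second gives $z=0$. The generator of $a=e^{i\varphi}$ has symbol $\Re(2ixy^2)+2|x|^2=-2|x|^2$, so $x=y=0$. Finally, real $a$ gives $t=0$. So the point is $\rho_0$, and the theorem applies.

The nilpotent approximation of $L$, at any point, has as a quotient the sub-Laplacian on the product of the Heisenberg group with $\R^2$. That operator is not analytic hypoelliptic [BG]. So analytic hypoellipticity does not pass to the nilpotent approximation, even for left invariant operators. For this reason Theorem 3.6 cannot be deduced from the stratified case by freezing coefficients.
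\end{example}

\begin{thebibliography}{HRW}

\bibitem[AB]{AB} P. Albano and A. Bove, \emph{Wave front set of solutions to sums of squares of vector fields}, Mem. Amer. Math. Soc. 221 (2013).

\bibitem[ABM]{ABM} P. Albano, A. Bove and M. Mughetti, \emph{Analytic hypoellipticity for sums of squares and the Treves conjecture}, J. Funct. Anal. 274 (2018); arXiv:1605.03801.

\bibitem[AC]{AC} J. Aguilar and J.-M. Combes, \emph{A class of analytic perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys. 22 (1971).

\bibitem[AG]{AG} V. I. Arnold and A. B. Givental, \emph{Symplectic geometry}, in Dynamical Systems IV, Springer, 1990.

\bibitem[BC]{BC} A. Bove and G. Chinni, \emph{Analytic and Gevrey hypoellipticity for perturbed sums of squares operators}, arXiv:1708.01307.

\bibitem[BeG]{BeG} R. Beals and P. Greiner, \emph{Calculus on Heisenberg manifolds}, Princeton Univ. Press, 1988.

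\bibitem[BG]{BG} M. S. Baouendi and C. Goulaouic, \emph{Nonanalytic-hypoellipticity for some degenerate elliptic operators}, Bull. Amer. Math. Soc. 78 (1972).

\bibitem[C1]{C1} M. Christ, \emph{Some non-analytic-hypoelliptic sums of squares of vector fields}, Bull. Amer. Math. Soc. 26 (1992).

\bibitem[C2]{C2} M. Christ, \emph{A necessary condition for analytic hypoellipticity}, Math. Res. Lett. 1 (1994).

\bibitem[Ch]{Ch} S. Chanillo, \emph{Kirillov theory, Treves strata, Schr\"odinger equations and analytic hypoellipticity of sums of squares}, arXiv:math/0107106.

\bibitem[CHL]{CHL} S. Chanillo, B. Helffer and A. Laptev, \emph{Nonlinear eigenvalues and analytic hypoellipticity}, J. Funct. Anal. 209 (2004).

\bibitem[FK]{FK} G. B. Folland and J. J. Kohn, \emph{The Neumann problem for the Cauchy--Riemann complex}, Princeton Univ. Press, 1972.

\bibitem[GS]{GS} A. Grigis and J. Sj\"ostrand, \emph{Front d'onde analytique et sommes de carr\'es de champs de vecteurs}, Duke Math. J. 52 (1985).

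\bibitem[H]{H} B. Helffer, \emph{Conditions n\'ecessaires d'hypoanalyticit\'e pour des op\'erateurs invariants \`a gauche homog\`enes sur un groupe nilpotent gradu\'e}, J. Differential Equations 44 (1982).

\bibitem[HH]{HH} N. Hanges and A. A. Himonas, \emph{Singular solutions for sums of squares of vector fields}, Comm. Partial Differential Equations 16 (1991).

\bibitem[Ho]{Ho} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).

\bibitem[HRW]{HRW} B. Helffer, D. Robert and X. P. Wang, \emph{Semiclassical analysis of a nonlinear eigenvalue problem and non analytic hypoellipticity}, arXiv:math/0304201.

\bibitem[HS]{HS} M. Hitrik and J. Sj\"ostrand, \emph{Two minicourses on analytic microlocal analysis}, arXiv:1508.00649.

\bibitem[LR]{LR} Pham The Lai and D. Robert, \emph{Sur un probl\`eme aux valeurs propres non lin\'eaire}, Israel J. Math. 36 (1980).

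\bibitem[M1]{M1} G. M\'etivier, \emph{Une classe d'op\'erateurs non hypoelliptiques analytiques}, Indiana Univ. Math. J. 29 (1980).

\bibitem[M2]{M2} G. M\'etivier, \emph{Analytic hypoellipticity for operators with multiple characteristics}, Comm. Partial Differential Equations 6 (1981).

\bibitem[Ma]{Ma} J. Martinet, \emph{Sur les singularit\'es des formes diff\'erentielles}, Ann. Inst. Fourier 20 (1970).

\bibitem[Mz]{Mz} A. Martinez, \emph{An introduction to semiclassical and microlocal analysis}, Springer, 2002.

\bibitem[Sj1]{Sj1} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).

\bibitem[Sj2]{Sj2} J. Sj\"ostrand, \emph{Analytic wavefront sets and operators with multiple characteristics}, Hokkaido Math. J. 12 (1983).

\bibitem[T]{T} D. S. Tartakoff, \emph{The local real analyticity of solutions to $\square_b$ and the $\bar\partial$-Neumann problem}, Acta Math. 145 (1980).

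\bibitem[Tr1]{Tr1} F. Treves, \emph{Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\bar\partial$-Neumann problem}, Comm. Partial Differential Equations 3 (1978).

\bibitem[Tr2]{Tr2} F. Treves, \emph{Symplectic geometry and analytic hypo-ellipticity}, Proc. Sympos. Pure Math. 65, Amer. Math. Soc., 1999.

\end{thebibliography}
\end{document}
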